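\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\e{\varepsilon}
\def\O{\Omega}
\def\L{\Lambda}
\def\a{\alpha}
\def\g{\gamma}
\def\d{\delta}
\def\k{\kappa}
\def\l{\lambda}
\def\s{\sigma}
\def\th{\theta}
\def\n{\nabla}
\def\de{\partial}
\def\Cy{\mathcal{C}}
\def\E{\mathcal{E}}
\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\Q{\mathcal{Q}}
\def\St{\mathcal{S}}
\def\les{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Free boundaries with many components]{One-phase free boundary solutions in $\R^3$ with any number of boundary components and no symmetry}
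\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any $k\ge2$ pairwise skew lines in $\R^3$, we construct global classical solutions of the one-phase free boundary problem whose zero phase consists of $k$ thin tubes, locally close to the lines. Hence the free boundary of a global solution in $\R^3$ can have any finite number of components, and a solution of finite topology need not have any symmetry. This is in contrast with the plane, where Traizet proved that there are only three solutions of finite topology. Our solutions grow like $(\log|x|)^k$, and their $2k$ ends approach the equilibrium configurations of logarithmically repelling points on the sphere.
\end{abstract}

\maketitle

\section{Introduction}

A global solution of the one-phase free boundary problem (FBP) is a continuous function $u:\R^n\to[0,\infty)$ such that
\begin{equation}\label{FBP}
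\left\{
\begin{aligned}
\Delta u=0 &\quad\text{in } \O:=\{u>0\},\\
|\n u|=1 &\quad\text{on } F(u):=\de\O.
\end{aligned}\right.
\end{equation}
This is the Euler--Lagrange equation of the energy $\int(|\n u|^2+1_{\{u>0\}})$ of Alt and Caffarelli \cite{AC}. Global solutions model the small-scale behaviour of free boundaries, much as complete minimal surfaces do in their theory. When $F(u)$ is smooth, $\O$ is also called an \emph{exceptional domain}.

Two natural restrictions have led to classification theorems. The first is \emph{finite topology}, meaning that $F(u)$ has finitely many components. Hauswirth, H\'elein and Pacard \cite{HHP} found the double hairpin solution in the plane and posed the classification problem. After the work of Khavinson, Lundberg and Teodorescu \cite{KLT}, Traizet \cite{Tr} proved that a planar exceptional domain of finite topology is a half-plane, the complement of a disk, or the double hairpin. The second restriction is \emph{finite Morse index}. Basulto and Kamburov \cite{BK} showed that in the plane it singles out the same three solutions. In $\R^3$, solutions of finite index are axially symmetric by a theorem of Fern\'andez-Real, Florit-Simon and Serra \cite{FFS}, and Liu, Wang, Wei and Yang \cite{LWWY} have completed their classification.

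Much less is known about finite topology when $n\ge3$. The expectation stated in \cite{BK} is that such solutions should be abundant. However, the global classical solutions in $\R^3$ that we know of in the literature are:
\begin{itemize}
\item the ball complement solution and the axially symmetric solution of Liu, Wang and Wei \cite{LWW};
\item the products with $\R$ of planar solutions, including the periodic ones of \cite{BSS};
\item the periodic perturbations of the cylinder, due to Fall, Minlend and Weth \cite{FMW}, and of the product double hairpin, due to Basulto and Kamburov \cite{BK2}.
\end{itemize}
Each has an infinite group of symmetries, and those of finite topology have at most two free boundary components. The homogeneous solutions of Hines, Kolesar and McGrath \cite{HKM} have complicated links, but are singular at the origin.

We show that in $\R^3$ finite topology neither bounds the number of components nor forces any symmetry. Denote by
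\[
\E(p):=-\sum_{j<l}\log|p_j-p_l|
\]
the logarithmic energy of a configuration $p=(p_1,\dots,p_{2k})$ of distinct points of $\Sp^2$.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and let $\ell_1,\dots,\ell_k$ be pairwise skew lines in $\R^3$. For every small enough $\e>0$ there is a global classical solution $u_\e$ of \eqref{FBP} with the following properties.
\begin{enumerate}[(i)]
\item The zero phase is the disjoint union of $k$ solid tubes around properly embedded curves $\g^1,\dots,\g^k$, and $\g^i\to\ell_i$ in $C^1_{\rm loc}$ as $\e\to0$. The free boundary has exactly $k$ components, each diffeomorphic to $\R\times\Sp^1$. The positive phase is diffeomorphic to $\R^3\setminus\bigcup_i\ell_i$.
\item Put $\L=\log(1/\e)$ and $\l(s)=\log(\sqrt{1+s^2}/\e)$. At arclength $s$, each tube has radius $\e(\l/\L)^{k-1}(1+O(\l^{-1/40}))$. Moreover,
\[
\lim_{R\to\infty}(\log R)^{-k}\max_{\overline{B_R}}u_\e=\e\L^{1-k}.
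\]
\item Let $p(s)$ be the configuration of the $2k$ outward unit tangents of the curves at arclength $\pm s$. The distance from $p(s)$ to the set of critical points of $\E$ tends to zero as $s\to\infty$.
\end{enumerate}
\end{theorem}

\begin{coro}\label{cor}
For every $n\ge3$ and $k\ge1$ there is a global classical solution in $\R^n$ with connected positive phase and exactly $k$ free boundary components. For $n=3$ and $k\geq3$, it can be chosen so that the identity is the only isometry of $\R^3$ preserving it.
\end{coro}

The theorem plays the role for \eqref{FBP} that the construction of Kapouleas \cite{Kap} plays for surfaces of constant mean curvature. The building block is the cylinder solution $(\log|(x_1,x_2)|)^+$. There are three difficulties.

First, this solution is unbounded, so the tubes interact more strongly as they move apart. Their radii have to grow without bound, and their directions keep turning at all scales, as for logarithmically interacting vortex filaments \cite{DPMR}. We do not prescribe the directions. We show that they follow a perturbed gradient flow of $\E$, and so never collide. This uses conservation of force, in the spirit of \cite{KKS}.

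Second, the linearized operator on the cylinder has bounded oscillating solutions. They generate the periodic tubes of \cite{FMW,MWW}, and they are the analogue of the resonances in \cite{MP}. On an infinite tube they can be neither avoided by a choice of $\e$ nor expected to vanish. We solve for them as in an initial value problem and control their amplitude for all time by an adiabatic invariant. Its effect is that the growth of the radius damps the oscillation.

Third, the symbol of the bending mode is $\xi^2\log(1/|\xi|)$ at low frequencies. We invert it with a truncated kernel and use the fact that the potential is constant inside a tube.

In Section \ref{sec:prelim} we fix notation and describe the linearized operator. In Section \ref{sec:tubes} we associate to a small datum $f$ a configuration of tubes and a positive harmonic function $u$ vanishing on them. Section \ref{sec:lin} shows that $|\n u|-1$ is close to $f$ on the tubes. Section \ref{sec:cons} contains the two a priori estimates, for the oscillation and for the directions. Theorem \ref{thm:main} and Corollary \ref{cor} are proved in Section \ref{sec:proof} by a fixed point argument. The Appendix supplies the convolution operators.

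\section{Preliminaries}\label{sec:prelim}

\begin{defn}
A global solution $u$ is \emph{classical} if $F(u)$ is a smooth hypersurface with $\O$ locally on one side of it, $u\in C^\infty(\overline\O)$, and \eqref{FBP} holds pointwise.
\end{defn}

The lines are fixed throughout, and $\e$ is small. Implied constants depend only on the lines and on choices made once and for all. We write $o(1)$ for a quantity that tends to $0$ as $\e\to0$, uniformly in all other variables. Put $\jb s=\sqrt{1+|s|^2}$ and $\log_*t=\log(2+|t|)$. Along with $\l=\log(\jb s/\e)$ we use the following functions of $s\in\R$:
\begin{equation}\label{weights}
\rho=\e\Big(\frac\l\L\Big)^{k-1},\quad \eta=\frac{\rho}{\jb s},\quad \d=\l^{-1/40},\quad m=\frac\eta\d,\quad \a=\l^{-19/20},\quad L=\jb s\l^{-2/3}.
\end{equation}
Here $\rho$ is the radius of a tube. The weights $\d$ and $m$ will bound its relative deviation from a cylinder and from a surface of revolution, and $\a$ will bound its turning on one dyadic scale. For $x\in\R^3$, the weights at $x$ are those at $s=|x|$. Since $\log(1/\eta)=\l+O(\log\l)$, every positive power of $\eta$ is smaller than every power of $1/\l$.

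We also regard the weights as functions of the stretched variable $\s=\int_0^s ds/\rho$. Primes denote $d/ds$ and dots denote $d/d\s$. Let $c_0=1/20$. On $|\s-\s_0|\le3c_0/\eta(\s_0)$ each weight is comparable to its value at $\s_0$. The logarithmic $\s$-derivatives of $\eta,m$ are $O(\eta)$, and those of $\rho,\d$ are $O(\eta/\l)$. Fix an even cut-off $\psi\in C_c^\infty(-c_0,c_0)$ equal to $1$ on $[-c_0/2,c_0/2]$, and a smooth nonincreasing $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

Let $\Cy=\R\times\Sp^1$, with coordinates $(\s,\th)$, be the boundary of $\{R>1\}\subset\R^3$, where $R$ is the distance to the $e_3$-axis. Put $e_\th=(\cos\th,\sin\th)\in\R^2\subset\R^3$. For a function $\phi$, we denote by $\bar\phi$ its average in $\th$, and set
\[
\phi^\perp=\phi-\bar\phi,\qquad \phi_1=\frac1\pi\int_0^{2\pi}\phi\, e_\th\,d\th .
\]
We write $\|\phi\|_{l,\s}$ for the $C^{l,1/2}$ norm on $(\s-1,\s+1)\times\Sp^1$.

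A bounded continuous $\phi$ on $\Cy$ has a unique bounded harmonic extension $\H\phi$ to $\{R>1\}$. The linearization of the gradient condition at $\log R$ is
\[
M\phi:=-\phi-\de_R\H\phi|_{R=1}.
\]
It multiplies $e^{i\xi\s+ij\th}$ by $M_j(\xi)=-|\xi|K_j'(|\xi|)/K_j(|\xi|)-1$, where $K_j$ is the modified Bessel function. In particular,
\[
M_0=|\xi|K_1/K_0-1,\qquad M_{\pm1}=|\xi|K_0/K_1,\qquad M_j\ge\max\{|j|,|\xi|\}-1 .
\]
The number $M_0(\xi)+1$ is the infimum of $\int_1^\infty(\varphi_R^2+\xi^2\varphi^2)R\,dR$ over decaying $\varphi$ with $\varphi(1)=1$. So it increases from $0$ to $\infty$ with positive derivative on $\xi>0$, and $M_0$ has a unique positive zero $\omega$, which is simple. The minimizer $\varphi(R)=K_0(\omega R)/K_0(\omega)$ satisfies $\varphi_R(1)=-1$ and $(R^2\varphi_R^2-\omega^2R^2\varphi^2)_R=-2\omega^2R\varphi^2$. Therefore
\begin{equation}\label{bessel}
\int_1^\infty(\varphi_R^2+\omega^2\varphi^2)R\,dR=1,\qquad 2\omega^2\int_1^\infty\varphi^2R\,dR=1-\omega^2>0 .
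\end{equation}

The symbol vanishes only at $(\xi,j)=(\pm\omega,0)$ and $(0,\pm1)$. Choose even $\chi_0,\chi_1\in C_c^\infty(\R)$ such that $\chi_0=1$ near $\pm\omega$, $\chi_0=0$ near $0$, $\chi_1=1$ near $0$ and $\operatorname{supp}\chi_1\subset(-\frac12,\frac12)$. Define the operator $\Pi$ and the kernels $h,q$ on $\R$ by
\[
\Pi\phi=\chi_0(D)\bar\phi+(\chi_1(D)\phi_1)\cdot e_\th,\qquad \hat h=\frac{\chi_0\,(\omega^2-\xi^2)}{M_0},\qquad \hat q=-\frac{\chi_1\,\xi^2}{M_1}.
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:linear}
\begin{enumerate}[(i)]
\item There is a bounded operator $P:C^{1,1/2}(\Cy)\to C^{2,1/2}(\Cy)$, given by convolution with a finite even measure, such that $MP=I-\Pi$.
\item $h$ is a Schwartz function. If $a$ and $\phi$ are bounded functions of $\s$ and $\ddot a+\omega^2a=h*\phi$, then $Ma=\chi_0(D)\phi$.
\item $q$ is even, $\int q=0$, and $q$ and each of its derivatives are $O(\jb t^{-1}\log_*^{-2}t)$.
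\end{enumerate}
\end{lemma}

\section{Thin tubes and their potentials}\label{sec:tubes}

Our unknown is a $k$-tuple $f$ of functions on $\Cy$, one for each line. We omit the index of the line when possible. Let $\K$ be the convex set of those $f$ with
\[
\|f\|_{1,\s}\le\d(\s),\qquad\|f^\perp\|_{1,\s}\le m(\s)\qquad\text{for all }\s .
\]
For $f\in\K$, and with $q_\eta(t):=\psi(\eta t)q(t)$, define
\begin{gather}
\ddot a+\omega^2a=h*(\bar f/\d),\quad a(0)=\dot a(0)=0,\qquad A:=(a^2+\dot a^2/\omega^2)^{1/2},\label{osc}\\
v:=\d\,\big(a+P(\bar f/\d)\big)+m\,P(f^\perp/m),\qquad \k(\s):=\int q_{\eta(\s')}(\s-\s')f_1(\s')\,d\s'\in\R^2 .\label{vk}
\end{gather}
Let $\g=\g^i$ be the curve with orthonormal frame $(n_1,n_2,T)$ determined by
\[
\g'=T,\qquad\dot T=\k_1n_1+\k_2n_2,\qquad\dot n_1=-\k_1T,\qquad\dot n_2=-\k_2T ,
\]
which at $s=0$ starts from a fixed point of $\ell_i$ with a fixed frame whose $T$ is tangent to $\ell_i$. Put $n_\th=n_1\cos\th+n_2\sin\th$. The tube around $\g$ is bounded by the surface
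\[
X(\s,\th)=\g+\rho\,(1+v)\,n_\th .
\]
Denote the $2k$ half-curves $s\mapsto\g^i(\pm s)$, $s\ge0$, by $\g_j$, and put $p_j=\g_j'$. Since the lines are skew, the $p_j(0)$ are distinct. By Sard's theorem we can fix a regular value $E_*>\E(p(0))$ of $\E$.

\begin{defn}
We call $f\in\K$ \emph{admissible} if $A\le1$ on every tube and $\E(p(s))\le E_*+1$ for all $s\ge0$.
\end{defn}

In the rest of this section and in the next two, $f$ is admissible. In particular $|p_j(s)-p_l(s)|\gtrsim1$ for $j\ne l$.

Given a base point $\g(s_0)$, we will often move it to the origin, rotate its frame to $(e_1,e_2,e_3)$ and dilate by $1/\rho_0$, where $\rho_0=\rho(s_0)$. We call this the \emph{blow-up} at $s_0$. In the blow-up we put $t=\s-\s_0$ and let $c(t)\in\R^2$ solve $\ddot c=\k$, $c(0)=\dot c(0)=0$. Weights in the estimates are evaluated at $s_0$.

\begin{lemma}\label{lem:geom}
\begin{enumerate}[(i)]
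\item $\|v\|_{2,\s}\les\d$ and $\|v^\perp\|_{2,\s}\les m$. Also $\k$ and each of its $\s$-derivatives are $O(m)$.
\item In the blow-up, for $|t|\le c_0/\eta$, we have $|\dot c|\les m|t|/\log_*t$ and
\[
|T-e_3-\dot c|+|n_\th-e_\th+(\dot c\cdot e_\th)e_3|\les m^2t^2/\log_*t .
\]
In particular, the frame changes by $O(\a)$ on the interval $|s-s_0|\le\jb{s_0}/2$.
\item For $s\ge1$ and $s_1\ge0$,
\begin{equation}\label{rays}
|\g_j(s_1)-s_1p_j(s)|\les\sqrt s+\a(s)(s+s_1)\log_*(s_1/s).
\end{equation}
For all $s,s_1\in\R$ and $i\ne i'$,
\begin{equation}\label{sep}
|\g^i(s)-\g^i(s_1)|\gtrsim|s-s_1|,\qquad|\g^i(s)-\g^{i'}(s_1)|\gtrsim\jb s+\jb{s_1}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{lem:linear} and the slow variation of the weights.

For (ii), note that $|\int q_\eta|\les1/\l$ and $|\int_r^\infty q_\eta|\les1/\log_*r$ for $r\ge0$. Let $I$ be an interval of length $|t|$, and let $r$ be the distance from $\s'$ to $\de I$. Then $\int_Iq_\eta(\s-\s')\,d\s$ is $O(1/\log_*r)$, and it is $O(|t|\jb r^{-1}\log_*^{-2}r)$ if $r\ge|t|$. Integration in $\s'$ gives the bound on $\dot c$. The frame matrix solves $\dot O=O\mathcal A(\k)$, with $\mathcal A$ linear. Hence
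\[
O(t)-I=O(t)\mathcal A(\dot c(t))-\int_0^tO\mathcal A(\k)\mathcal A(\dot c),
\]
which gives the expansion. Finally, $m^2/(\eta^2\l)=\a$.

By (ii), $|p_j(s_1)-p_j(s)|\les\a(s)(1+|\log(s_1/s)|)$ for $s_1\ge\sqrt s$, because then $\l(s_1)\ge\l(s)/2$. Integration gives \eqref{rays}. For bounded parameters, \eqref{sep} holds because the curves are $o(1)$-close to the lines in $C^1$. For large parameters it follows from (ii), \eqref{rays} and the separation of the $p_j$.
\end{proof}

Let $d(x)$ be the distance to the union of the curves. Their curvature is $|\k|/\rho\les\l^{1/40}/\jb s$. So by \eqref{sep} the Fermi coordinates $x=\g(s)+rn_\th$ are valid for $r\le2L(s)$, and there $r=d(x)$. In particular, the tubes are embedded and disjoint. Let $F$ be the union of their boundaries and $\O$ their exterior.

For $k-\frac{19}{20}\le\nu\le k$, consider the following function, which is harmonic off the curves:
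\[
u_\nu(x):=\e\L^{1-k}\Big[\frac k\nu\L^\nu-\frac12\sum_{j=1}^{2k}\int_0^\infty\l(s)^{\nu-1}\Big(\frac1{|x-\g_j(s)|}-\frac1{\jb{\g_j(s)}}\Big)ds\Big].
\]

\begin{prop}\label{prop:u}
There is a unique harmonic function $u$ in $\O$ that vanishes on $F$ and satisfies $u-u_k=O(\rho\a\l)$. It is positive, the implied constant is uniform, and
\begin{equation}\label{usize}
u=\rho\log(d/\rho)+O(\rho\a\l)\quad\text{in }\O .
\end{equation}
\end{prop}
\begin{proof}
Let $x\in\overline\O$ and $\l=\l(x)$. The range $s\ge C\jb x$ contributes $O(\l^{\nu-1})$ to the integrals. By \eqref{rays}, $\jb{\g_j(s)}=\jb s(1+O(\a+\jb s^{-1/2}))$, so
\[
\frac12\sum_j\int_0^{C\jb x}\frac{\l(s)^{\nu-1}}{\jb{\g_j(s)}}\,ds=\frac k\nu(\l^\nu-\L^\nu)+O(\a\l^\nu).
\]
Comparing the nearest curve with its tangent line by Lemma \ref{lem:geom}, we also get
\[
\frac12\sum_j\int_0^{C\jb x}\frac{\l(s)^{\nu-1}}{|x-\g_j(s)|}\,ds=\l^{\nu-1}\log\frac{\jb x}{d}+O(\a\l^\nu).
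\]
Thus
\[
u_\nu=\rho\,\l^{\nu-k}\Big[\frac k\nu\l-\log\frac{\jb x}d+O(\a\l)\Big].
\]
In $\overline\O$ we have $-C\le\log(\jb x/d)\le\l+O(1)$, and $\log(\jb x/\rho)=\l+O(\log\l)$. Hence $u_k$ satisfies \eqref{usize}, while for fixed $\nu<k$ the function $u_\nu$ is positive and comparable to $\rho\l^{\nu-k+1}$.

In particular $u_{k-19/20}\approx\rho\a\l$ dominates a multiple of $|u_k|$ on $F$. Solving in $\O\cap B_R$ and letting $R\to\infty$ gives $u$. The barrier $u_{k-1/2}$ grows faster than $\rho\a\l$, so the maximum principle gives uniqueness and $u\ge0$. By \eqref{usize}, $u\not\equiv0$.
\end{proof}

We extend $u$ by zero, and regard $g:=|\n u|\big|_F$ as a $k$-tuple of functions of $(\s,\th)$. \emph{Our goal is to find an admissible $f$ with $g\equiv1$.} In the blow-up we denote the rescaled function $u/\rho_0$ by $U$, and put $W=U-\log R$. Away from the tubes, $u$ is modelled on the potential of $2k$ rays,
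\[
\Xi_p(x):=\frac12\sum_{j=1}^{2k}\log(|x|-x\cdot p_j).
\]

\begin{prop}\label{prop:grad}
\begin{enumerate}[(i)]
\item In the blow-up, $|W|\les\d+\a\log_*|x|$ in $\overline\O\cap\{|x|\le\eta^{-1/6}\}$. On bounded parts of $\overline\O$, $W=O(\d)$ in $C^{2,1/2}$. In particular $g=1+O(\d)$.
\item $|\n u|\les\rho/d$ in $\O$. At $x=\g(s)+rn_\th\in\overline\O$ with $r\le2L$,
\begin{equation}\label{grad}
\Big|\n u-\frac\rho rn_\th\Big|\les\frac\rho r\Big(\frac{\d}{\log_*^{3/4}(r/\rho)}+\a\log\l\Big)+\frac\rho{\jb s}.
\end{equation}
\item Let $s$ be large, and let $x_*=\g_j(s)-sp_j(s)$. Suppose that $x$ lies on the normal disk at $\g_j(s)$ with $L/2\le d\le2L$, or that $s\le|x|\le2s$ and $d\gtrsim s$. Then
\[
\n u(x)=\rho(s)\n\Xi_{p(s)}(x-x_*)+O\big(\rho\,\a\log\l/d+\rho\,s^{-3/2}\big).
\]
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $R_1=\eta^{-1/3}$, and consider the part of $\O$ where $R,|x_3|<R_1$. There the curve stays within $O(mR_1^2)=o(\d)$ of the axis. Hence $|W|\les\d$ on $F$, and $|W|\les\a\l$ throughout by \eqref{usize}. The maximum principle bounds $|W|$ by the harmonic function
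\[
C\d+C\a\l\Big(\frac{2\log(2R)}{\log R_1}+\frac{2x_3^2-R^2}{R_1^2}\Big).
\]
This gives the first claim, and Schauder estimates \cite{GT} give the rest.

(ii) Let $R=d(x)/\rho(x)$ be large and put $B=B_{d\log R}(x)$. We claim that if $w$ is harmonic in $\O\cap B$, continuous on its closure, and $|w|\le H$, then
\begin{equation}\label{oscl}
|\n w(x)|\les\frac{H\log\log R}{d\log R}.
\end{equation}
Let $w_0$ be harmonic in $B$, with $|w_0|\le H$ and $w_0=w$ on $\de B\cap\overline\O$. Then $|\n w_0(x)|\les H/(d\log R)$. Consider the Newtonian potential of arclength on the parts of the curves inside $2B$. It is $\gtrsim\log R$ on $F\cap B$, since the tubes have radius $\les\rho(x)$ there. It is $\les\log\log R$ on $B_{d/2}(x)$ by \eqref{sep}. By the maximum principle, $|w-w_0|\les H\log\log R/\log R$ on $B_{d/2}(x)$, and \eqref{oscl} follows.

For $R\le\eta^{-1/10}$ we apply \eqref{oscl} to $W$ and use (i). This gives \eqref{grad} in that range. For $R\ge\eta^{-1/10}$ we apply it to $u-u_k$ and obtain
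\begin{equation}\label{outer}
|\n(u-u_k)|\les\rho\,\a\log\l/d .
\end{equation}
Now $\n u_k(x)=\frac12\sum_j\int_0^\infty\rho(s_1)\frac{x-\g_j(s_1)}{|x-\g_j(s_1)|^3}\,ds_1=O(\rho/d)$. If $x=\g(s)+rn_\th$, replace the arc $|s_1-s|\le\jb s/2$ by its tangent segment with the constant density $\rho(s)$. This moves $\g(s_1)$ by $O(\a|s_1-s|)$ and changes the density by $O(\rho/\l)$, so it changes the integral by $O(\rho\a/r)$. The rest of the curves, and the rest of the tangent line, contribute $O(\rho/\jb s)$. This proves (ii).

(iii) The field $\rho(s)\n\Xi_{p(s)}(x-x_*)$ is given by the same integral, with the rays $x_*+s_1p_l(s)$ in place of $\g_l(s_1)$ and with density $\rho(s)$. The arc nearest to $x$ is compared as above. Elsewhere the kernel is $O((s+s_1)^{-2})$ and its gradient is $O((s+s_1)^{-3})$. By \eqref{rays}, the error from there is $O(\rho\a/s+\rho s^{-3/2})$. We conclude by \eqref{outer}.
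\end{proof}

\section{Linearization of the gradient condition}\label{sec:lin}

The construction \eqref{osc}--\eqref{vk} is an approximate right inverse of the gradient condition, in the following sense.

\begin{prop}\label{prop:lin}
There is $\tau=\tau(\e)=o(1)$ such that, for every admissible $f$ and every $\s$,
\[
\|g-1-f\|_{1,\s}\le\tau\,\d(\s),\qquad\|g^\perp-f^\perp\|_{1,\s}\le\tau\,m(\s).
\]
\end{prop}

We work in the blow-up at a base point, and put $m_*:=m+\sup_{|t|\le c_0/\eta}|g^\perp|$. Let $X_0(t,\th)$ be the surface of revolution obtained by setting $\k$ and $v^\perp$ equal to zero. Let $X_c=te_3+e_\th$ parametrize the cylinder, and put
\[
Y:=c-(\dot c\cdot e_\th)e_3+v^\perp e_\th .
\]
By Lemma \ref{lem:geom}, for $|t|\le c_0/\eta$,
\begin{equation}\label{XY}
\begin{gathered}
|X_0-X_c|\les\d\jb t,\qquad|X-X_0|\les\min\{\a\jb t,m\jb t^2\},\\
|Y|\les\frac{m\jb t^2}{\log_*t},\qquad|X-X_0-Y|\les(\d+m\jb t)\frac{m\jb t^2}{\log_*t}.
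\end{gathered}
\end{equation}
Write $g\,dA=G\,dt\,d\th$, where $dA$ is the area element of $F$. Expanding $|\de_tX\times\de_\th X|$ gives
\begin{equation}\label{G}
G=1+O(\d),\qquad G^\perp=g^\perp+v^\perp-\k\cdot e_\th+O(\d m_*).
\end{equation}

Since $\Delta U=g\,dA$ and $U$ grows sublinearly, Liouville's theorem gives
\begin{equation}\label{riesz}
U(x)=\text{const}-\frac1{4\pi}\int_F\Big(\frac1{|x-X|}-\frac1{\jb X}\Big)g\,dA,\qquad x\in\R^3 .
\end{equation}
For functions on $\R^3$, $\perp$ will mean subtraction of the average over rotations about the $e_3$-axis. Let $\Gamma(x,X)=(|x-X|^{-1})^\perp$. It makes no difference whether we average in $x$ or in $X$. Hence $\int\Gamma(x,X_0)\,d\th=0$, and
\begin{equation}\label{perp}
-4\pi U^\perp(x)=\iint\psi(\eta t)\Big[\Gamma(x,X_0)G^\perp+\big(\Gamma(x,X)-\Gamma(x,X_0)\big)G\Big]dt\,d\th+U_{\rm far}(x).
\end{equation}
The last term accounts for the rest of $F$. It vanishes on the axis, and by \eqref{sep} it satisfies $|\n^lU_{\rm far}|\les\eta^l$ for $l=1,2$ and $|x|\le2L/\rho$. For bounded $x$ and $|X|\ge|x|+1/4$, we have
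\begin{equation}\label{Gamma}
|\n_X^l\Gamma|\les|X|^{-2-l},\qquad|\n_x^2\n_X^l\Gamma|\les|X|^{-3-l}.
\end{equation}

Near the tube we use the chart $\Psi(t,R,\th)=\g+(\rho/\rho_0)(R+v)n_\th$, $R\ge1$. Put $\tilde W=W\circ\Psi$ and $\Q=\{|t|<2,\ 1\le R<2\}$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item In $C^{2,1/2}(\Q)$ we have $\tilde W=O(\d)$ and $\tilde W^\perp=O(m_*)$. In $C^{0,1/2}(\Q)$ the flat Laplacian satisfies $\Delta\tilde W=O(\d^2)$ and $\Delta\tilde W^\perp=O(\d m_*)$.
\item Let $\zeta=v^\perp+c\cdot e_\th$. On $\Q\cap\{R=1\}$,
\begin{align*}
\tilde W&=-v+O(\d^2),&\tilde W^\perp&=-\zeta+O(\d m)&&\text{in }C^{2,1/2},\\
g-1&=-v+\de_R\tilde W+O(\d^2),&g^\perp&=-\zeta+\de_R\tilde W^\perp+O(\d m_*)&&\text{in }C^{1,1/2}.
\end{align*}
\item If $x_3=0$ and $3/2\le R\le2L/\rho$, then $|\n U^\perp|+R|\n^2U^\perp|\les m_*\log(1/(\eta R))$.
\end{enumerate}
\end{lemma}
\begin{proof}
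Let $\Psi_0$ be the chart with $\k$ and $v^\perp$ set to zero. On bounded sets, $\Psi_0-\mathrm{id}=O(\d)$ and $\Psi-\Psi_0=O(m)$ in $C^{2,1/2}$.

We first show that $|\tilde W^\perp|\les m_*$ for $|t|,R\le3$. Write $U=U_1+U_2$, where $U_1$ is the Newtonian potential of the part $|t|\le10$ of the tube. The map $\Psi\circ\Psi_0^{-1}$ changes distances by a factor $1+O(m)$, and $G^\perp=O(m_*)$. Hence $U_1\circ\Psi$ is within $O(m_*)$ of a function independent of $\th$. Likewise $U_1^\perp=O(m_*)$ in $B_{1/2}$. Since $U=0$ in $B_{1/2}$, also $U_2^\perp=O(m_*)$ there. Restricting \eqref{perp} to $|t|>10$ and using \eqref{XY} and \eqref{Gamma}, we get in $B_8$
\[
|\n^2U_2^\perp|\les\int\big(m_*\jb t^{-3}+m\jb t^{-2}\big)dt+\eta^2\les m_* .
\]
So $U_2^\perp=O(m_*)$ in $B_8$. The gradients of $U_2$ and $\log R$ are bounded in the region considered, and the claim follows.

On $F$ we have $W=-\log R$, which gives the first line of (ii). The function $\tilde W$ is harmonic for the metric pulled back by $\Psi$, and it is $O(\d)$ in $C^{2,1/2}$ by Proposition \ref{prop:grad}. The Laplacian $\Delta_0$ of the metric pulled back by $\Psi_0$ commutes with $\perp$, so $\Delta_0\tilde W^\perp=O(\d m)$. Schauder estimates now give (i).

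The second line of (ii) comes from expanding $g=|\n\log R+\n W|$. The remainder is a smooth, rotation equivariant expression in $\Psi$, $D\Psi$ and $D\tilde W$ that vanishes to second order at $\Psi=\mathrm{id}$, $\tilde W=0$. Therefore it is $O(\d^2)$, and its $\perp$ part is $O(\d m_*)$.

For (iii), \eqref{perp} and \eqref{XY} give, for $l=1,2$,
\[
|\n^lU^\perp|\les\int_{|t|\le c_0/\eta}\Big(\frac{m_*}{(R+|t|)^{1+l}}+\frac{m\jb t^2}{(R+|t|)^{2+l}}\Big)dt+\eta^l .\qedhere
\]
\end{proof}

The next lemma extracts the linear content of the fact that $U$ vanishes inside the tube. Let $\Gamma_x=\Gamma(x,X_c)$, regarded as a function on $\Cy$. For $x\in B_{1/2}$, both $\Gamma_x$ and its first derivatives in $X$ are $O(\jb t^{-3})$ by \eqref{Gamma}, because $\Gamma(x,\cdot)$ vanishes on the axis.

\begin{lemma}\label{lem:null}
For every fixed $x\in B_{1/2}$,
\[
\iint\psi(\eta t)\big[\Gamma_xg^\perp-(M\Gamma_x)v^\perp\big]dt\,d\th=\iint_{|t|\le3c_0/\eta}(\Pi\Gamma_x)f^\perp\,dt\,d\th+o(m_*).
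\]
\end{lemma}
\begin{proof}
The left side of \eqref{perp} is zero, and $U_{\rm far}(x)=O(\eta)=o(m)$. We expand $\Gamma(x,X)$ to first order about $X_0$. Then we replace $X-X_0$ by $Y$, $X_0$ by $X_c$, and the factor $G$ by $1$. By \eqref{XY}, \eqref{G} and \eqref{Gamma}, the total error is at most a constant times
\[
\d m_*+\int_{|t|\le c_0/\eta}(\d+m\jb t)\frac{m\,dt}{\jb t\log_*t}\les\d m_*+m\big(\d\log\l+\l^{-39/40}\big)=o(m_*).
\]
Here we used $\a\le\d$ for the second order term. Thus
\[
\iint\psi(\eta t)\big[\Gamma_x(g^\perp+v^\perp-\k\cdot e_\th)+\n_X\Gamma(x,X_c)\cdot Y\big]=o(m_*).
\]
Integrate by parts the components of $Y$ tangent to $\Cy$. The $\th$-component gives $\Gamma_x\,c\cdot e_\th$. The axial component gives $\Gamma_x\,\k\cdot e_\th$, up to an error $O(\eta m)$ from $\psi$. Since $\Gamma(x,\cdot)$ is bounded and harmonic in $\{R>1\}$, we have $\Gamma+\de_R\Gamma=-M\Gamma_x$ on $\Cy$. Therefore
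\begin{equation}\label{null}
\iint\psi(\eta t)\big[\Gamma_xg^\perp-(M\Gamma_x)(v^\perp+c\cdot e_\th)\big]=o(m_*).
\end{equation}

It remains to evaluate the term with $c$. Put $\Gamma^1=\int\Gamma_xe_\th\,d\th$. The function $\int(M\Gamma_x)e_\th\,d\th$ is $O(\jb t^{-3})$, and its Fourier transform is $M_1\hat\Gamma^1=o(|\xi|)$ at $\xi=0$. Its first two moments therefore vanish. So it equals $\ddot\Upsilon$ for a function with $|\Upsilon|\les\jb t^{-1}$ and $|\dot\Upsilon|\les\jb t^{-2}$. By the definition of $q$,
\[
\Upsilon*q=\chi_1(D)\Gamma^1 .
\]
Put $\Upsilon_\eta=\psi(\eta t)\Upsilon$. Two integrations by parts, Lemma \ref{lem:geom}(ii) and \eqref{vk} give
\[
\int\psi(\eta t)\ddot\Upsilon\cdot c=\int\Upsilon_\eta\cdot\k+O(m/\l)=\int\big(\Upsilon_\eta*q_{\eta(\s_0+t)}\big)(t)\cdot f_1\,dt+O(m/\l).
\]
The last integrand vanishes for $|t|\ge3c_0/\eta$. Let $\tilde\eta\approx\eta$. As $\|\Upsilon_\eta\|_{L^1}\les\l$ and $|q-q_{\tilde\eta}|\les\eta/\l^2$, we have $|\Upsilon_\eta*(q-q_{\tilde\eta})|\les\eta/\l$. The function $\Upsilon-\Upsilon_\eta$ is $O(\eta)$ with derivative $O(\eta^2)$. Since $\int q=0$,
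\[
|(\Upsilon-\Upsilon_\eta)*q|\les\eta\int|q(t)|\min\{1,\eta|t|\}\,dt\les\eta/\l .
\]
So on $|t|\le3c_0/\eta$ we may replace $\Upsilon_\eta*q_{\eta(\s_0+t)}$ by $\chi_1(D)\Gamma^1$, at a total cost $O(m/\l)$. Finally, $\chi_1(D)\Gamma^1\cdot f_1=\int(\Pi\Gamma_x)f^\perp d\th$. Inserting this in \eqref{null} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Take any sequence $\e\to0$, with admissible $f$ and base points $\s_0$. It suffices to show that along a subsequence
\begin{equation}\label{goal}
\|g-1-f\|_{1,\s_0}=o(\d),\qquad\|g^\perp-f^\perp\|_{1,\s_0}=o(m_*).
\end{equation}
Indeed, the second estimate then holds uniformly. For $\epsilon>0$, the finite number $\mathfrak m=\sup|g^\perp|/(m+\epsilon)$ satisfies $\mathfrak m\le1+o(1)(1+\mathfrak m)$. Letting $\epsilon\to0$ gives $m_*\les m$.

\emph{Step 1: uniform convergence suffices.} Let $Z=\H P(\bar f/\d)$. By Lemma \ref{lem:local}, the Laplacian of $\tilde W/\d(\s_0)+Z$ is $o(1)$ in $C^{0,1/2}$. Its boundary values are $-a+o(1)$ in $C^{2,1/2}$, and $a$ is bounded in $C^4$. So near $\{R=1,|t|\le1\}$ this function is $o(1)$ in $C^{2,1/2}$, up to a function bounded in $C^3$. Use Lemma \ref{lem:local}(ii), the identity $MP=I-\Pi$ and the fact that $\Pi$ is smoothing. We find that on $|t|\le1$ the function $(g-1-f)/\d$ is $o(1)$ in $C^{1,1/2}$, up to a function bounded in $C^2$. The same holds for $(g^\perp-f^\perp)/m_*$: take $Z=(m(\s_0)/m_*)\H P(f^\perp/m)$, and replace $a$ by $c\cdot e_\th/m_*$. By interpolation, it is enough to show that these two precompact sequences can only have the limit zero.

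\emph{Step 2: the first estimate.} Along a subsequence, $f/\d\to\phi$ and $a\to a_\infty$ locally uniformly in $t$, and $\phi$ is independent of $\th$. Then $v/\d\to v_\infty=a_\infty+P\phi$, and $Mv_\infty=\phi$ by Lemma \ref{lem:linear}. Since $\a=o(\d)$, Proposition \ref{prop:grad}(i) shows that $W/\d$ converges to a \emph{bounded} harmonic function in $\{R>1\}$ with boundary values $-v_\infty$. Hence
\begin{equation}\label{Wlim}
W/\d\to-\H v_\infty\quad\text{locally in }C^2\text{ up to the boundary}.
\end{equation}
Consequently $(g-1)/\d\to Mv_\infty=\phi$, as required.

\emph{Step 3: the second estimate.} Along a subsequence, $f^\perp/m_*\to\phi$ and $v^\perp/m_*\to P\phi$ locally uniformly, and $g^\perp/m_*$ converges weakly to a bounded $g_\infty$. We pass to the limit in Lemma \ref{lem:null} and use $PM\Gamma_x=\Gamma_x-\Pi\Gamma_x$. This gives
\[
\iint\Gamma_x\,(g_\infty-\phi)\,dt\,d\th=0\qquad\text{for all }x\in B_{1/2}.
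\]
The bounded density $g_\infty-\phi$ has zero mean in $\th$. So its single layer potential, integrated first in $\th$, is bounded and continuous in $\R^3$ and harmonic off $\Cy$. It vanishes in $B_{1/2}$, hence inside the cylinder, and hence outside by the uniqueness of bounded harmonic extensions. Therefore $g_\infty=\phi$, and \eqref{goal} is proved.
\end{proof}

\section{Two conservation laws}\label{sec:cons}

For $N\ge-1$ put $\chi_{[N]}(\s)=\chi(\s-N)\chi(-\s-N)$. This function equals $1$ for $|\s|\le N$ and vanishes for $|\s|\ge N+1$. In particular $\chi_{[-1]}\equiv0$. In this section we assume that $f$ is admissible and solves
\begin{equation}\label{fix}
f=\chi_{[N]}\,(f-g+1).
\end{equation}
Then $\|f\|_{1,\s}\les\tau\d$ by Proposition \ref{prop:lin}, and $g=1$ for $|\s|\le N$. Let $s_N$ be the arclength corresponding to $\s=\max\{N,0\}$. We show that $f$ is admissible with room to spare, uniformly in $N$.

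\begin{prop}[The oscillation stays small]\label{prop:adiab}
$\sup A=o(1)$.
\end{prop}
\begin{proof}
By \eqref{osc}, $|\dot A|\les|h*(\bar f/\d)|$. So $A$ changes by only $O(\tau)$ beyond $\pm s_N$. By symmetry, it suffices to consider $0\le s\le s_N$, where $g=1$.

\emph{Step 1: averaging.} Put $b(s)=\rho(1+\bar v)$ and $\mu=m/\rho=\l^{1/40}/\jb s$. For $b\le r\le L$, let $V=(V_1,V_2,V_3)$ be the components of $\n u$ in the frame $(T,n_\th,\de_\th n_\th)$ at the point $\g(s)+(r+\rho v^\perp)n_\th$. Thus $r=b$ corresponds to $F$. Let $\de$ stand for $\de_s$, $\de_r$ or $r^{-1}\de_\th$. By Proposition \ref{prop:grad}, Lemma \ref{lem:local}(i),(iii) and $m_*\les m$,
\[
|V|+r|\de V|\les\rho/r,\qquad|V^\perp|+r|\de V^\perp|\les\mu\rho\log(\jb s/r).
\]
In the variable $\tilde r=r+\rho v^\perp$, the Euclidean metric is $(1-\tilde r\k\cdot e_\th/\rho)^2ds^2+d\tilde r^2+\tilde r^2d\th^2$. So the equations $\operatorname{div}\n u=0$ and $\operatorname{curl}\n u=0$ differ from their flat cylindrical forms by multiples of $\de V$ and $V/r$. The coefficients of these multiples are smooth functions, vanishing at zero, of
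\[
r\k\cdot e_\th/\rho,\qquad r\k\cdot\de_\th e_\th/\rho,\qquad\rho v^\perp/r,\qquad\de(\rho v^\perp).
\]
These quantities are $O(\mu r)$ and have zero mean in $\th$. Hence only quadratic errors survive averaging in $\th$.

Let $u^0=\rho\log(r/\rho)$, so that $\de_s^2u^0=O(\rho/\jb s^2)$, and put $w=(\bar V_1-\de_su^0,\bar V_2-\de_ru^0)$. We obtain
\begin{equation}\label{divcurl}
\de_sw_1+r^{-1}\de_r(rw_2)=\mathsf e_1,\qquad\de_sw_2-\de_rw_1=\mathsf e_2,\qquad|\mathsf e_1|+|\mathsf e_2|\les\mu^2\rho\log(\jb s/r).
\end{equation}
On $r=b$ the vector $V$ is the unit normal. For the same reason as above,
\begin{equation}\label{bc}
(\bar V_1,\bar V_2)=(-b',1)/\sqrt{1+b'^2}+O(m^2)\quad\text{on }r=b .
\end{equation}

The right side of \eqref{grad} also bounds $|w|$. At $r=L$ there is a better bound,
\begin{equation}\label{wL}
|w(s,L)|\les\rho\,\a\log\l/L+\rho\jb s^{-3/2}.
\end{equation}
For bounded $s$ this follows from \eqref{grad}. For large $s$ we use Proposition \ref{prop:grad}(iii). Near the ray through $p_j$, $\Xi_p$ is the logarithm of the distance to that ray plus a smooth function $\Xi^0$ with $x\cdot\n\Xi^0=k-1$. Hence the averaged components of $\rho\n\Xi_p$ are $((k-1)\rho/s,\rho/L)+O(\rho L/s^2)$. These agree with $(\de_su^0,\de_ru^0)$ up to the stated error, because $\rho'=(k-1)\rho s/(\l\jb s^2)$ and $\log(L/\rho)=\l+O(\log\l)$.

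\emph{Step 2: the flux.} Define
\[
J(s)=\frac12\int_b^L(w_2^2-w_1^2)\,r\,dr-\frac{b^2-\rho^2}4+\frac{\rho^2}2\log\frac b\rho .
\]
By \eqref{divcurl},
\[
\de_s\big[\tfrac r2(w_2^2-w_1^2)\big]=\de_r(rw_1w_2)+r(w_2\mathsf e_2-w_1\mathsf e_1).
\]
Integrate in $r$. The terms at $r=L$ are $O(L|w(s,L)|^2)$, and by \eqref{grad} the bulk term is $O(\mu^2\rho^2L\,\l^{-2/3}\log\l)$. By \eqref{weights} and \eqref{wL}, both are $O(\mathsf r)$, where
\[
\mathsf r:=\rho^2\big(\l^{-6/5}\jb s^{-1}+\l^{-2/3}\jb s^{-2}\big).
\]
By \eqref{bc} and $\de_su^0=\rho'(\log(r/\rho)-1)$, the term at $r=b$ is
\[
-b\Big[w_1w_2+\frac{b'}2(w_2^2-w_1^2)\Big]=\frac{b'}2\Big(b-\frac{\rho^2}b\Big)+\rho'\Big(\log\frac b\rho-1\Big)\big(b\sqrt{1+b'^2}-\rho\big)+O(\rho m^2).
\]
Adding the derivative of the remaining terms of $J$, we get
\begin{align}
J'&=\rho\rho'\Big[\log(1+\bar v)+\big(\log(1+\bar v)-1\big)\big((1+\bar v)\sqrt{1+b'^2}-1\big)\Big]+O(\mathsf r)\notag\\
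&=\rho\rho'\d^2\Big[\frac{a^2-\dot a^2}2+o(1)\Big]+O(\mathsf r).\label{Jprime}
\end{align}
In the last step the terms linear in $\bar v$ cancel, and we used $\bar v=\d(a+o(1))$ and $b'=\d(\dot a+o(1))$.

\emph{Step 3: the flux measures the amplitude.} We claim that
\begin{equation}\label{Jval}
J=\rho^2\d^2\Big[-\frac{1-\omega^2}4A^2+o(1)\Big].
\end{equation}
Take a sequence of blow-ups with $\e\to0$. Now $f/\d\to0$, so $v_\infty=a_\infty$ solves $\ddot a_\infty+\omega^2a_\infty=0$. By \eqref{Wlim}, $w/\d\to-(\dot a_\infty\varphi,a_\infty\varphi_R)$ locally uniformly in $R=r/\rho$. By \eqref{grad}, the range $R\ge R_0$ contributes to $J/(\rho\d)^2$ at most a constant times
\[
\log^{-1/2}R_0+\d^{-2}\big(\a^2\l\log^2\l+\l^{-4/3}\big)=\log^{-1/2}R_0+o(1).
\]
Therefore $J/(\rho\d)^2$ tends to the value at $t=0$ of
\[
\frac12\int_1^\infty(a_\infty^2\varphi_R^2-\dot a_\infty^2\varphi^2)R\,dR-\frac{a_\infty^2}2 .
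\]
Now \eqref{bessel} gives \eqref{Jval}.

\emph{Step 4: the adiabatic invariant.} Put $c_\omega=(1+\omega^2)/(4\omega^2)$. By \eqref{Jprime} and \eqref{Jval},
\[
(\rho J)'=\rho^2\rho'\d^2\big[-c_\omega(\dot a^2-\omega^2a^2)+o(1)\big]+O(\rho\,\mathsf r).
\]
By \eqref{osc}, $\dot a^2-\omega^2a^2=\rho\,(a\dot a)'+o(1)$. Hence $\tilde J:=\rho J+c_\omega\rho^3\rho'\d^2a\dot a$ satisfies
\[
|\tilde J'|\le o(1)\,\rho^3\d^2\Big(\frac1{\l\jb s}+\frac1{\jb s^2}\Big),
\]
where we used $\l^{-6/5}=o(\d^2/\l)$ and $\l^{-2/3}=o(\d^2)$. Since $k\ge2$, $\rho^3\d^2$ is a constant times a \emph{positive} power of $\l$. So the integral of the right side over $[0,s]$ is $o(\rho^3\d^2)$, evaluated at $s$. Also $\tilde J(0)=o(\rho^3\d^2)$, because $A(0)=0$. Thus $\tilde J(s)=o(\rho^3\d^2)$, and \eqref{Jval} gives $A=o(1)$.
\end{proof}

\begin{prop}[The ends repel each other]\label{prop:ends}
For small $\e$, we have $\E(p(s))\le E_*+1/2$ for all $s\ge0$.
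\end{prop}
\begin{proof}
Define the stress tensor $\St=\frac12|\n u|^2I-\n u\otimes\n u$ in $\O$, and $\St=-\frac12I$ in the tubes. It is divergence free on each side of $F$, and its normal component is continuous where $g=1$. So $\operatorname{div}\St=0$ in $B_{s_N/2}$ if $s_N$ is large.

Let $S_0$ be a large constant, let $S_0\le s\le s_N/4$, and put $\varpi=\d(s)+s^{-1/2}$. By \eqref{rays}, $\hat\g_j:=\g_j/|\g_j|$ satisfies $|\hat\g_j-p_j|+s|\hat\g_j'|\les\varpi$. Fix a smooth $\vartheta$ on $[-1,1]$ that equals $1$ near $1$ and is supported close to $1$. Put
\[
\vartheta_j(x)=\vartheta\Big(\frac x{|x|}\cdot\hat\g_j(|x|)\Big),\qquad\beta_s(x)=\chi(2-|x|/s),\qquad Y_j(s)=\int\vartheta_j\,\St\n\beta_s\,dx\in\R^3 .
\]
The support of $\vartheta$ is chosen so that $\vartheta_j$ sees only the $j$-th end. Thus $Y_j$ is the force transmitted along that end.

Where $d\le L$, \eqref{grad} gives $\St=\rho^2r^{-2}(\frac12I-n_\th\otimes n_\th+O(\d))$. There we also have $x/|x|=p_j+O(\varpi)$ and $n_\th\cdot p_j=O(\a)$. The inside of the tube and the region $d\ge L$ contribute $O(\rho^2\log\l)$ to $Y_j$. Hence
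\begin{equation}\label{Y}
Y_j=\pi\rho^2\l\,\big(p_j+O(\varpi)\big).
\end{equation}

Since $\operatorname{div}\St=0$, we have $Y_j'=-\int(\de_s\beta_s)\St\n\vartheta_j\,dx$. On the support of this integrand $d\gtrsim s$. Let $\St_p$ be the stress tensor of $\Xi_p$. By Proposition \ref{prop:grad}(iii),
\[
Y_j'=\frac{\rho^2}s\Big(\int_{\Sp^2}\St_p\n\big[\vartheta(p_j\cdot x/|x|)\big]+O(\varpi)\Big).
\]
The tensor $\St_p$ is homogeneous of degree $-2$ and divergence free off the rays. So the integral over $\Sp^2$ does not depend on the cut-off. It equals $-\lim_{r\to0}\oint\St_p\mathbf n$, taken over the circle of radius $r$ about $p_j$ in $\Sp^2$, with outer conormal $\mathbf n$.

On $\Sp^2$ we have $\Xi_p=\sum_l\log|x-p_l|+\text{const}$ and $x\cdot\n\Xi_p=k$. Let $\n_j\E$ be the spherical gradient of $\E$ in $p_j$, and put $\mathbf b=kp_j-\n_j\E$. On the circle,
\[
\n\Xi_p=\frac{\mathbf n}r+\mathbf b+O(r),\qquad\St_p\mathbf n=-\frac{\mathbf n}{2r^2}-\frac{\mathbf b}r+O(1),\qquad\oint\mathbf n=-2\pi\sin^2r\;p_j .
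\]
Therefore
\[
Y_j'=\frac{\pi\rho^2}s\big((2k-1)p_j-2\n_j\E(p)+O(\varpi)\big).
\]
Together with \eqref{Y}, this shows that $\tilde p_j:=Y_j/|Y_j|$ satisfies
\begin{equation}\label{flow}
\tilde p=p+O(\varpi),\qquad\tilde p\,'=-\frac2{\l s}\big(\n\E(\tilde p)+O(\varpi)\big).
\end{equation}

The level set $\{\E=E_*\}$ is compact and contains no critical point. So we can fix $S_0$, independently of $\e$ and $N$, such that for small $\e$ the function $\E(\tilde p)$ has negative derivative whenever it equals $E_*$, and
\[
|\E(\tilde p)-\E(p)|<\tfrac14\min\{1,E_*-\E(p(0))\}.
\]
On $[0,S_0]$ we have $p=p(0)+o(1)$. Hence $\E(\tilde p)<E_*$ on $[S_0,s_N/4]$. Finally, $\k$ vanishes for $|s|\ge2s_N+2$. So by Lemma \ref{lem:geom}(ii), $p$ changes by only $o(1)$ beyond $\max\{S_0,s_N/4\}$.
\end{proof}

\section{Construction of the solutions}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
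Fix $\e$ small. For $N\ge0$, let $\K_N$ be the set of $f\in\K$ that vanish for $|\s|\ge N+1$. It is convex, and compact in the uniform norm. The function
\[
\Theta(f):=\max\Big\{\sup A,\ \sup_s\E(p(s))-E_*\Big\}\in[0,\infty]
\]
is continuous on $\K_N$. Indeed, the right side of \eqref{osc} depends continuously on $f$ in $L^1$, and $p$ is constant beyond a fixed $s$. We have $\Theta(0)=0$, and $f$ is admissible exactly when $\Theta(f)\le1$.

If admissible data converge locally uniformly, then so do $v$, $\k$, the curves and $u_k$. By Schauder estimates and the uniqueness in Proposition \ref{prop:u}, so does $g$.

Let $N(f)\in[-1,N]$ be a continuous function of $\Theta(f)$ that equals $N$ when $\Theta\le1/2$ and $-1$ when $\Theta\ge1$. Define
\[
\Phi(f)=\begin{cases}\chi_{[N(f)]}\,(f-g+1)&\text{if }\Theta(f)\le1,\\0&\text{if }\Theta(f)>1.\end{cases}
\]
This map is continuous, and it takes $\K_N$ into itself by Proposition \ref{prop:lin}. By Schauder's theorem it has a fixed point $f$. If $\Theta(f)>1$, then $f=0$, which is absurd. So $f$ is admissible and solves \eqref{fix} with $N(f)$ in place of $N$. Propositions \ref{prop:adiab} and \ref{prop:ends} give $\Theta(f)\le1/2$. Hence $N(f)=N$, and $g=1$ for $|\s|\le N$.

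Let $N\to\infty$. A subsequence of the fixed points converges locally uniformly to an admissible $f$ with $g\equiv1$. The corresponding function $u_\e:=u$ solves \eqref{FBP}, and its free boundary $F$ is of class $C^{2,1/2}$. By the theorem of Kinderlehrer and Nirenberg \cite{KN}, a $C^1$ free boundary of a solution of \eqref{FBP} that is $C^2$ up to the boundary is analytic. So $u_\e$ is classical.

By Lemma \ref{lem:geom}, the curves are $C^1$-close to the lines in a large ball and transversal to all larger spheres. This gives (i). Part (ii) follows from $v=O(\d)$ and \eqref{usize}.

For (iii), note that the derivation of \eqref{flow} now applies for all $s\ge S_0$, and that $\varpi\to0$ as $s\to\infty$. In the time $2\log\l$, the curve $\tilde p$ follows the negative gradient flow of $\E$ in a compact set, up to an error that tends to zero. So each regular value of $\E$ is eventually crossed only downwards. Since regular values are dense, $\E(\tilde p)$ converges. If $\tilde p$ accumulated at a noncritical point, then $\E(\tilde p)$ would drop by a fixed amount at arbitrarily late times, a contradiction.
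\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $k=1$ take the half-space solution. For $k\ge2$ extend $u_\e$ constantly in the remaining $n-3$ variables.

Let $n=3$ and $k\ge3$. Choose the lines so that their mutual distances are distinct and the feet of their common perpendiculars are not coplanar. An isometry of their union preserves each line and fixes each foot, so it is the identity.

Let $\mathcal G_\e$ be the group of isometries preserving $u_\e$. The pairs of points that realize the distance between the two closest tubes lie in a fixed ball, by \eqref{sep}. So the groups $\mathcal G_\e$ lie in a fixed compact set. Any limit of their elements as $\e\to0$ preserves $\bigcup_i\ell_i$ and is therefore the identity. A Lie group has no nontrivial subgroups near the identity, so $\mathcal G_\e$ is trivial for small $\e$.
\end{proof}

\appendix

\section{Convolution operators on the cylinder}

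\begin{proof}[Proof of Lemma \ref{lem:linear}]
(i) Inverting $M+2$ amounts to finding a bounded harmonic function $Z$ in $\{R>1\}$ with $Z-\de_RZ$ prescribed on $\Cy$. By the maximum principle and Schauder theory, $(M+2)^{-1}$ is bounded from $C^{1,1/2}$ to $C^{2,1/2}$ and is convolution with a probability measure $\mathfrak n$ on the group $\Cy$. Its transform $\hat{\mathfrak n}=1/(M_j(\xi)+2)$ belongs to $L^4(\R\times\mathbb Z)$. So the finite measure $\mathfrak n*\mathfrak n$ has a density in $L^2$, and hence in $L^1$.

The function $1-4\hat{\mathfrak n}^2$ vanishes only at $(\pm\omega,0)$ and $(0,\pm1)$, and $\hat\Pi=1$ near these points. Choose a real, even, smooth, compactly supported function $\varkappa$ that is nonzero at these points and supported in $\{\hat\Pi=1\}$. Wiener's lemma \cite{Ru} says that if $F_0\in L^1(\Cy)$ and $1+\hat F_0$ has no zeros, then $1/(1+\hat F_0)$ is the transform of a finite measure. Hence
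\[
\frac{1-\hat\Pi}{1-4\hat{\mathfrak n}^2}=\frac{(1-\hat\Pi)(1-4\hat{\mathfrak n}^2)}{(1-4\hat{\mathfrak n}^2)^2+\varkappa^2}
\]
is the transform of a finite even measure $\mathfrak n_1$. Put $P\phi=\mathfrak n*(\mathfrak n_1*\phi+2\,\mathfrak n*\mathfrak n_1*\phi)$. Since $M(\mathfrak n*\phi)=\phi-2\,\mathfrak n*\phi$, we get $MP=I-\Pi$.

(ii) The zeros $\pm\omega$ of $M_0$ are simple, so $\hat h\in C_c^\infty$. The equation for $a$ forces $\operatorname{supp}\hat a\subset\operatorname{supp}\chi_0$. Near this set $M_0/(\omega^2-\xi^2)$ is smooth. Multiplying the transformed equation by it gives $Ma=\chi_0(D)\phi$.

(iii) We have $\hat q=-\chi_1|\xi|K_1(|\xi|)/K_0(|\xi|)$. The expansions of $K_0$ and $K_1$ at the origin give $\hat q(0)=0$ and
\[
|\de_\xi^l\hat q|\les|\xi|^{-l}\log^{-2}(1/|\xi|),\qquad l=1,2 .
\]
For large $t$, write $q(t)=-\frac1{\pi t}\int_0^\infty\de_\xi\hat q\,\sin(t\xi)\,d\xi$. Use $|\sin(t\xi)|\le t\xi$ on $\xi<1/t$, and integrate by parts on $\xi>1/t$. This gives $|q(t)|\les t^{-1}\log^{-2}t$. Since $\hat q$ has compact support, $q$ is the convolution of itself with a Schwartz function, so its derivatives obey the same bound.
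\end{proof}

\end{document}
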